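\documentclass{amsproc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}\newtheorem{Rem}[Thm]{Remark}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\wt{\operatorname{wt}}
\def\cc{\mathsf{c}}
\def\sn{\mathsf{s}}
\def\eps{\varepsilon}
\def\d{\partial}

\begin{document}

\title{A normal form for a real $n$-submanifold in $\mathbb{C}^{n}$ near a parabolic CR singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give the formal classification of real surfaces in $\C^2$ at a CR singularity with Bishop invariant $1/2$. An isolated singularity of this kind has infinitely many real invariants. In $\C^n$, $n\geq3$, a generic parabolic singularity has none. In both cases formal equivalence does not imply holomorphic equivalence, even for real algebraic submanifolds.
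\end{abstract}

\maketitle

\section{Introduction and Main Results}

A CR singularity of a real submanifold of a complex space is a point near which the complex tangent spaces do not have constant dimension. Bishop~\cite{B} found the first invariant of such a point. At a nondegenerate CR singularity, a real surface in $\C^2$ can be written as
\begin{equation}
w=z\bar z+\lambda(z^2+\bar z^2)+O(3),\qquad \lambda\in[0,\infty],
\end{equation}
where $\lambda=\infty$ stands for $w=z^2+\bar z^2+O(3)$. The point is elliptic, parabolic or hyperbolic according as $\lambda<1/2$, $\lambda=1/2$ or $\lambda>1/2$.

Moser and Webster~\cite{MW} obtained a polynomial formal normal form for $0<\lambda<1/2$ and for the non-exceptional values $\lambda>1/2$. Their transformation converges in the first case and can diverge in the second. Holomorphically flat surfaces with exceptional $\lambda>1/2$ were classified by Klime\v{s} and Stolovitch~\cite{KS}. For $\lambda=0$, Huang and Yin~\cite{HY} completed a partial normal form of Moser~\cite{Mos}. A surface which is not equivalent to the quadric is formally equivalent to
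\begin{equation}\label{HY}
w=z\bar z+2\Re\Big\{z^s+\sum_{j>s}a_jz^j\Big\},\qquad a_j=0\ \text{ for } j\equiv0,1 \bmod s,
\end{equation}
and formal equivalences between real analytic surfaces of this kind converge. Burcea~\cite{Bu} carried the formal construction over to submanifolds of codimension two in $\C^{N+1}$.

None of these results applies when $\lambda=1/2$. There the classification is known inside a single formal class. Ahern and Gong~\cite{AG} showed that the real analytic $n$-submanifolds of $\C^n$ with a hypersurface of parabolic points are formally equivalent to the quadric, and that they have infinitely many holomorphic moduli. This is the parabolic result presented in the recent survey~\cite{GS}. The class has infinite codimension, and for $n=2$ it contains no isolated singularity. Outside it we know only of normalizations of low order; see \cite{W1}, \cite{Cof}.

In this paper we classify all parabolic surfaces formally, and also the generic parabolic points in every dimension. We then show that the formal and the holomorphic classifications differ.

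Write the coordinates of $\C^n$, $n\geq2$, as $(z,W)$, with $W=(\zeta,w)\in\C^{n-2}\times\C$, $z=x+iy$ and $u=\Re\zeta$. The \emph{normal weight} of $x,y,z$ is $1$, and that of $u,\zeta,w$ is $2$. Let $M$ be a formal real $n$-submanifold whose complex tangent space at $0$ is a line and whose Bishop invariant is $1/2$. After a polynomial change of coordinates,
\begin{equation}\label{M}
M:\quad w=x^2+F(x,y,u),\qquad \Im\zeta=E(x,y,u),
\end{equation}
where $F$ is complex, $E$ is real, and both have normal weight at least $3$. This is Bishop's form, in which the part of $E$ of normal weight $2$ has been removed by subtracting multiples of $z^2$ and $w$ from $\zeta$. Theorem~\ref{PML} shows that $M$ is formally equivalent to
\begin{equation}\label{MV}
\Im\zeta=0,\qquad w=x^2+V(y,u),\qquad V=\sum_{j\geq0}v_j(u)y^j,
\end{equation}
with $V$ real and of normal weight at least $3$.

\begin{Def}
The \emph{order} $s\in\{3,4,\dots,\infty\}$ of the parabolic point is the vanishing order of $V(y,0)$. A point of finite order is \emph{versal} if $dv_1(0),\dots,dv_{s-2}(0)$ are linearly independent. This requires $n\geq s$.
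\end{Def}

Both notions are formal invariants. For a real analytic surface, $s$ is finite exactly when the CR singularity is isolated. For $n\geq3$, the versal points of order $3$ are singled out among all parabolic points by an open and dense condition on the $3$-jet. These facts are proved in Section 2.

\begin{Thm}\label{T1}
Let $n=2$. If $s=\infty$, then $M$ is formally equivalent to $w=x^2$. If $s<\infty$, then a formal biholomorphism sends $M$ to
\begin{equation}\label{NF}
w=x^2+\eps y^s+\sum_{j>s}a_jy^j,\qquad a_j\in\R,\qquad a_j=0\ \text{ for } j\equiv0,-1\bmod s,
\end{equation}
where $\eps=1$ for odd $s$ and $\eps=\pm1$ for even $s$. For odd $s$ this map is unique. For even $s$ it is unique up to composition with $(z,w)\mapsto(-z,w)$.
\end{Thm}

So $s$, $\eps$ and the $a_j$ form a complete set of formal invariants, up to the substitution $a_j\mapsto(-1)^ja_j$ when $s$ is even. At an isolated parabolic point the formal automorphism group has at most two elements, and no finite jet determines the formal class.

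\begin{Thm}\label{T2}
Let $0$ be a versal parabolic point of order $s$.

\textup{(a)} If $s$ is odd, then $M$ is formally equivalent to
\begin{equation}\label{Ns}
\Im\zeta=0,\qquad w=x^2+y^s+u_1y+\dots+u_{s-2}y^{s-2}.
\end{equation}
The components of the transformation which correspond to $z,\zeta_1,\dots,\zeta_{s-2},w$ are unique.

\textup{(b)} If $s$ is even, then $M$ is formally equivalent to
\begin{equation}\label{Ne}
\Im W=0,\qquad w=x^2+\eps y^s+u_1y+\dots+u_{s-2}y^{s-2}+\phi(u,w)\,y^{3s/2-1},
\end{equation}
with $\eps=\pm1$ and $\phi$ real. The sign $\eps$ is an invariant, and so is $c=\phi(0)$ up to the factor $(-1)^{3s/2-1}$. If $\d\phi/\d u_j(0)\neq0$ for some $j\geq s-1$, one can take $\phi=c+u_{s-1}$.
\end{Thm}

In particular, for $n\geq3$ every generic parabolic point is formally equivalent to $w=x^2+y^3+u_1y$, $\Im\zeta=0$.

All these forms are preserved by the reflection $\kappa_0(z,W)=(-\bar z,\overline W)$. Pulling it back gives a formal antiholomorphic involution $\kappa_M$ which preserves $M$. We shall see that $\kappa_M$ does not depend on the normalizing map. Our last theorem says that it typically diverges.

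\begin{Thm}\label{T3}
Let $M$ in \eqref{M} be real analytic, and let $k\geq3$ be an integer. For almost every $b>0$, and then for almost every $t\in\R$, the submanifold
\begin{equation}\label{Mt}
M_t:\quad w=x^2+F(x,y,u)+\frac{it\,y^k}{b-y},\qquad \Im\zeta=E(x,y,u)
\end{equation}
has the following properties.

\textup{(a)} The involution $\kappa_{M_t}$ diverges.

\textup{(b)} No local biholomorphism sends $M_t$ into $\C\times\R^{n-1}$.
\end{Thm}

\begin{Cor}\label{C}
\textup{(a)} Every finite jet of a surface \eqref{M} with $s<\infty$ is the jet of a real algebraic surface which is formally, but not holomorphically, equivalent to its complex conjugate.

\textup{(b)} For odd $s$ with $3\leq s\leq n$, the formal class of \eqref{Ns} contains uncountably many holomorphically inequivalent real algebraic germs.
\end{Cor}

Thus the convergence theorem of \cite{HY} has no parabolic counterpart, although \eqref{HY} and \eqref{NF} look alike. The flattening theorems for elliptic points \cite{MW}, \cite{HK} have none either. We do not decide whether the series in \eqref{NF} converges for real analytic $M$, and we do not give a complete set of holomorphic invariants. For $n\geq3$, we leave \eqref{MV} as a partial normal form at non-versal points, and likewise \eqref{Ne} when the last hypothesis of Theorem~\ref{T2}(b) fails.

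The construction follows the strategy of \cite{HY} in the form given to it in \cite{Bu}. A first normalization leaves free parameters coming from the infinite dimensional automorphism group of the quadric. One then adds the lowest surviving term to the model, and changes the weights so that the new model is homogeneous. Each free parameter now acts on a definite later coefficient. Here the surviving term is $y^s$, so $x$ must have weight $s/2$ when $y$ has weight $1$. The holomorphic coordinate $x+iy$ is then not homogeneous. We get around this by reducing the mapping problem to one real equation, \eqref{main} below, which does not contain $x$. Lemma~\ref{split} takes the place of the Fischer decomposition used in \cite{Bu}.

Several related ideas should be credited. The leading part of \eqref{main} is the equivalence problem for families of forms $P(y)(dy)^{-2}$, whose versal deformations were found by Kostov~\cite{K}. The removal of the exponents $j\equiv-1$ has a counterpart for nilpotent Hamiltonians~\cite{BS}. Lemma~\ref{pol} is an argument of Ilyashenko~\cite{I} and P\'erez-Marco~\cite{PM}. Gong~\cite{G1} used a linearized equation at the parabolic quadric to prove that Webster's symplectic normalization of Lagrangian surfaces~\cite{W2} diverges. For divergence at hyperbolic points see \cite{MW}, \cite{G2} and the recent paper~\cite{Ch}.

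Section 2 contains the partial normal form and the weights. The normal forms are constructed in Sections 3 and 4, and the uniqueness statements are proved in Section 5. Section 6 deals with divergence.

\section{Preliminaries, notations and a parabolic Moser Lemma}

Series are formal unless stated otherwise, and a \emph{real} series is one with real coefficients. Put $\eta=-iz=y-ix$. Every complex series in $(z,W)$ can be written uniquely as $B(\eta,W)+iA(\eta,W)$ with $A,B$ real. For a real series $A$ define
\[
\cc A=\sum_{k\geq0}\frac{(-1)^kx^{2k}}{(2k)!}\,\d_\eta^{2k}A(y,W),\qquad
\sn A=\sum_{k\geq0}\frac{(-1)^kx^{2k+1}}{(2k+1)!}\,\d_\eta^{2k+1}A(y,W).
\]
Taylor's formula gives $A(y-ix,W)=\cc A-i\,\sn A$. Hence, for real $W$,
\begin{equation}\label{reim}
\Re(B+iA)=\cc B+\sn A,\qquad \Im(B+iA)=\cc A-\sn B.
\end{equation}

\begin{Lem}\label{split}
Substitute $W=(u,x^2)$. Then $\cc$ maps the real polynomials in $(\eta,W)$ of normal weight $k$ bijectively onto the real polynomials in $(x,y,u)$ of normal weight $k$ which are even in $x$. The operator $\sn$ maps those divisible by $\eta$ bijectively onto those which are odd in $x$.
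\end{Lem}

\begin{proof}
Identify even polynomials with polynomials in $(y,u,w)$ by $w=x^2$. Then
\[
\cc=1-\tfrac12w\d_y^2+\cdots,\qquad \sn=x\big(1-\tfrac16w\d_y^2+\cdots\big)\d_y .
\]
The operator $w\d_y^2$ preserves the normal weight and is nilpotent in each weight.
\end{proof}

\begin{Thm}[Parabolic Moser Lemma]\label{PML}
Let $M$ be given by \eqref{M}. There is a unique formal map
\[
\Phi=(z+f,\,W+g),\qquad f=\beta+i\alpha,\qquad g=\gamma+i\delta,
\]
which sends $M$ to a submanifold \eqref{MV} and has the following properties: $f$ has normal weight at least $2$, $g$ has normal weight at least $3$, and the real series $\alpha,\beta,\gamma,\delta$ in $(\eta,W)$ satisfy $\alpha(0,W)=0$, $\gamma(0,W)=0$.
\end{Thm}

\begin{proof}
Write $g=(g_\zeta,g_w)$. With $W=(u+iE,\,x^2+F)$, we have to solve
\[
\Im(W+g)=0,\qquad \Re(w+g_w)=(x+\Re f)^2+V(y+\Im f,\,u+\Re g_\zeta).
\]
Denote homogeneous parts by subscripts. By \eqref{reim}, the terms of normal weight $k\geq3$ give
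\begin{equation}\label{lin1}
\begin{split}
\cc\delta_k-\sn\gamma_k&=-(E_k,\Im F_k)+\cdots,\\
2x(\cc\beta_{k-1}+\sn\alpha_{k-1})+V_k(y,u)&=\Re F_k+\Re g_{w,k}+\cdots,
\end{split}
\end{equation}
where now $W=(u,x^2)$. The dots are sums of products of at least two coefficients of $F_j,E_j,f_{j-1},g_j,V_j$ with $j<k$.

By Lemma~\ref{split}, the first equation determines $\gamma_k$ and $\delta_k$ uniquely. Setting $x=0$ in the second determines $V_k$. What remains is divisible by $x$, and Lemma~\ref{split} determines $\alpha_{k-1}$ and $\beta_{k-1}$.
\end{proof}

\begin{Rem}\label{hom}
The coefficients of $f_{k-1},g_k,V_k$ are universal polynomials in the real and imaginary parts of the coefficients of $F$ and $E$. Give the coefficients of $F_j,E_j$ the rank $j-2$. The construction commutes with the dilations $(z,W)\mapsto(rz,r^2W)$, so these polynomials are homogeneous of rank $k-2$.

In particular $V_3=vy^3+\ell(u)y$ depends linearly on $(F_3,E_3)$, and every $V_3$ occurs. The point is versal of order $3$ exactly when $v\neq0$ and $\ell\neq0$, which is an open and dense condition for $n\geq3$.
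\end{Rem}

Next we find all maps between partial normal forms. It is convenient to allow slightly more general equations. Let $P(y,W)$ be a real series such that $P-w$ has normal weight at least $3$, and set
\[
N_P:\quad \Im W=0,\qquad x^2=P(y,W).
\]
The form \eqref{MV} is the case $P=w-V$. For a real series $A(y,W)$ put
\[
\mathsf C_PA=\sum_{k\geq0}\frac{(-P)^k}{(2k)!}\,\d_y^{2k}A,\qquad
\mathsf S_PA=\sum_{k\geq0}\frac{(-P)^k}{(2k+1)!}\,\d_y^{2k+1}A .
\]

\begin{Pro}\label{maps}
\textup{(a)} A series in $(z,W)$ which takes real values on $N_P$ is a real series in $W$ alone.

\textup{(b)} The formal biholomorphisms from $N_P$ to $N_{\widetilde P}$ are exactly the invertible maps
\begin{equation}\label{form}
(z,W)\longmapsto\big(iA(-iz,W),\,C(W)\big)
\end{equation}
with $A$ and $C$ real, vanishing at $0$, and such that
\begin{equation}\label{main}
\widetilde P\big(\mathsf C_PA,\,C(W)\big)=P\cdot(\mathsf S_PA)^2
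\end{equation}
in the independent variables $(y,W)$.
\end{Pro}

\begin{proof}
Parametrize $N_P$ by $(x,y,u)$. On $N_P$ the vector $W$ is real and even in $x$, and it equals $(u,x^2)$ up to terms of higher normal weight.

(a) Let the series be $C+iD$. Its imaginary part $\cc D-\sn C$ vanishes. Since $\cc D$ is even and $\sn C$ is odd, both vanish. Apply Lemma~\ref{split} to the lowest homogeneous parts of $D$ and of $C-C(0,W)$. It shows that both series are zero.

(b) By (a), the $W$-component of the map is a real series $C(W)$. Let the $z$-component be $B+iA$, and let $a\eta$ and $b\eta$ be the terms of normal weight $1$ in $A$ and $B$. The mapping condition is
\begin{equation}\label{cond}
(\cc B+\sn A)^2=\widetilde P\big(\cc A-\sn B,\,C(W)\big)\quad\text{on } N_P.
\end{equation}
In normal weight $2$, the left side is $(by+ax)^2$ and the right side does not contain $y$. So $b=0$, and $a\neq0$ by invertibility. Replacing $x$ by $-x$ and subtracting, we get
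\[
4\,\cc B\cdot\sn A=\widetilde P(\cc A-\sn B,C)-\widetilde P(\cc A+\sn B,C).
\]
Suppose that $B\neq0$ has lowest part $B_m$. The left side begins with $4ax\,\cc B_m\neq0$, of normal weight $m+1$. The right side has normal weight at least $m+2$, because $\d_y\widetilde P$ has normal weight at least $2$. Hence $B=0$.

Now \eqref{cond} is even in $x$. The relation $x^2=P$ identifies $\R[[x^2,y,u]]$ with $\R[[y,W]]$. On $N_P$ we have $\cc A=\mathsf C_PA$ and $\sn A=x\,\mathsf S_PA$. So \eqref{cond} is equivalent to \eqref{main}.
\end{proof}

\begin{Cor}\label{inv}
The order and versality are formal invariants of $M$. The involution $\kappa_M=\Psi^{-1}\circ\kappa_0\circ\Psi$ is the same for every formal biholomorphism $\Psi$ from $M$ to any $N_P$.
\end{Cor}

\begin{proof}
The reflection $\kappa_0$ is $(\eta,W)\mapsto(\bar\eta,\overline W)$, so it commutes with every map \eqref{form}. This proves the second claim.

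For the first, $s$ is the order of $P(y,0)$. Versality means that the series $\d P/\d W_j(y,0)$ span $\R[[y]]/(y^{s-1})$. By \eqref{main}, the formal diffeomorphism $(y,W)\mapsto(\mathsf C_PA,C(W))$ pulls $\widetilde P$ back to a unit times $P$. Setting $W=0$ shows that the orders agree. Now differentiate \eqref{main} in $W$ at $W=0$. The series $P(y,0)$ and $\d_y\widetilde P(y,0)$ lie in $(y^{s-1})$. So the two spans correspond under an automorphism of $\R[[y]]/(y^{s-1})$ followed by multiplication by a unit.
\end{proof}

Let $n=2$ and write $dz\wedge dw|_M=J\,dx\wedge dy$. The CR singularities are the zeros of $J$, and the ideal $(\Re J,\Im J)$ is formally invariant. For \eqref{MV} we have $J=\d_yV-2ix$, so this ideal has codimension $s-1$. If $M$ is real analytic, $\Im J=0$ is a smooth curve, and $s-1$ is the vanishing order of $\Re J$ along it. Hence the singularity is isolated exactly when $s<\infty$.

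\medskip
\noindent\textbf{The system of weights.} From now on let $s<\infty$. We set
\[
\wt y=1,\qquad \wt w=s,\qquad \wt u_j=s-j\ \ (j\leq s-2),\qquad \wt u_j=s\ \ (j\geq s-1).
\]
The word \emph{weight} alone will refer to this system. Every component of $W$ has weight at least $2$. Suppose that $P$ and $\widetilde P$ have the same lowest part $P_0$, of weight $s$. We look for solutions of \eqref{main} with
\begin{equation}\label{exp}
\begin{split}
P&=P_0+\sum_{k\geq1}P_k,\qquad \widetilde P=P_0+\sum_{k\geq1}\widetilde P_k,\\
A&=y+\sum_{k\geq1}A_k,\qquad C=W+\sum_{k\geq1}C_k .
\end{split}
\end{equation}
Here a term of index $k$ is homogeneous, and its weight exceeds that of the corresponding leading term by $k$. Maps of this form are invertible.

The purpose of these weights is that $P\d_y^2$ raises the weight by at least $s-2\geq1$. So only the first terms of $\mathsf C_P$ and $\mathsf S_P$ act at leading order. The part of \eqref{main} of weight $s+k$ reads
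\begin{equation}\label{lin2}
\mathcal LA_k-C_k\cdot\d_WP_0-\widetilde P_k=-P_k+\mathcal E_k,\qquad
\mathcal LA:=2P_0\,\d_yA-A\,\d_yP_0 .
\end{equation}
The remainder $\mathcal E_k$ is a polynomial in the coefficients of $A_j,C_j,P_j,\widetilde P_j$ with $1\leq j<k$. In each of its monomials the indices add up to at most $k$.

\section{Proof of Theorem \ref{T1} -- Case $n=2$}

By Theorem~\ref{PML} we may assume that $M$ is $w=x^2+V(y)$. If $s=\infty$, then $V=0$. Otherwise, the dilation $(z,w)\mapsto(az,a^2w)$ with $a\in\R\setminus\{0\}$ multiplies $v_s$ by $a^{2-s}$. So we may assume that $v_s=\eps$. Then $P_0=w-\eps y^s$ and
\begin{equation}\label{Lmon}
\mathcal L(y^jw^l)=2j\,y^{j-1}w^{l+1}+\eps(s-2j)\,y^{j+s-1}w^l .
\end{equation}

\begin{Lem}\label{dec}
Let $m>s$. Every real polynomial in $(y,w)$ of weight $m$ can be written uniquely as
\[
\mathcal LA-C(w)+a_my^m,
\]
where $A(y,w)$ has weight $m-s+1$, $C(w)$ has weight $m$, and $a_m=0$ if $m\equiv0,-1\bmod s$.
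\end{Lem}

\begin{proof}
Write $m=qs+r$ with $0\leq r\leq s-1$. The polynomials of weight $m$ have the basis
\[
e_l=y^{r+ls}w^{q-l},\qquad 0\leq l\leq q.
\]
Put $j_l=r+1+ls$. The monomials of weight $m-s+1$ are $y^{j_l}w^{q-1-l}$ for $0\leq l<q$, together with $w^q$ when $r=s-1$. By \eqref{Lmon},
\[
\mathcal L(y^{j_l}w^{q-1-l})=2j_l\,e_l+\eps(s-2j_l)\,e_{l+1}.
\]
Since $j_l\neq0$, these $q$ vectors and $e_q$ form a basis. Let $H$ be the hyperplane spanned by the $q$ vectors. Then
\begin{equation}\label{prod}
e_0\equiv\Big(\prod_{l=0}^{q-1}\frac{\eps(2j_l-s)}{2j_l}\Big)\,e_q \pmod H .
\end{equation}
In each case exactly one further vector is available, and we must check that it is not in $H$.

\textbf{(1) Case $1\leq r\leq s-2$.} The further vector is $y^m=e_q$.

\textbf{(2) Case $r=0$.} It is $C=w^q=e_0$. Here $2j_l-s=2+(2l-1)s$, which is not zero because $s\geq3$. So $e_0\notin H$ by \eqref{prod}.

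\textbf{(3) Case $r=s-1$.} It is $\mathcal L(w^q)=\eps s\,e_0$. Here $2j_l-s=(2l+1)s\neq0$, so again $e_0\notin H$.
\end{proof}

For the normal form \eqref{NF} we have $\widetilde P_k=-a_{s+k}y^{s+k}$, and \eqref{lin2} becomes
\begin{equation}\label{rec}
\mathcal LA_k-C_k+a_{s+k}y^{s+k}=-P_k+\mathcal E_k .
\end{equation}
Lemma~\ref{dec} and induction on $k$ give exactly one solution of \eqref{main} of the form \eqref{exp} with $\widetilde P$ in normal form. By Proposition~\ref{maps}, it defines a formal biholomorphism from $M$ to \eqref{NF}.

\begin{Rem}\label{jet}
Assume that the coordinates \eqref{M} are scaled so that $v_s=\eps$. The recursions \eqref{lin1} and \eqref{rec} show that $a_j$ depends only on the $j$-jet of $F$. If $j>s$ and $j\not\equiv0,-1\bmod s$, then adding $cy^j$ to $F$, with $c$ real, adds $c$ to $a_j$.
\end{Rem}

\section{Proof of Theorem \ref{T2} -- Case of a versal point}

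We start from \eqref{MV} and make three changes which preserve that form. We replace $w$ by $w-v_0(\zeta)$. We use a dilation in $(z,w)$ to get $v_s(0)=\eps$, with $\eps=1$ if $s$ is odd. By versality, we can then take $v_1(\zeta),\dots,v_{s-2}(\zeta)$ as the coordinates $\zeta_1,\dots,\zeta_{s-2}$. Since $v_{s-1}(0)=0$ and each $u_j$ has weight at least $2$, the lowest part of $P=w-V$ is now
\[
P_0=w-\eps y^s-u_1y-\dots-u_{s-2}y^{s-2}.
\]
We leave the coordinates $\zeta_j$ with $j\geq s-1$ unchanged. Let $C_k^w$ and $C_k^j$ be the components of $C_k$ corresponding to $w$ and $\zeta_j$. Then
\[
C_k\cdot\d_WP_0=C_k^w-\sum_{j=1}^{s-2}C_k^j\,y^j .
\]
This is an arbitrary polynomial of weight $s+k$ and of degree at most $s-2$ in $y$, and it determines these components. The operator $\mathcal L$ is linear over $\R[W]$, and
\begin{equation}\label{top}
\mathcal L(y^j)=\eps(s-2j)\,y^{j+s-1}+\text{terms of lower degree in } y .
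\end{equation}

\textbf{(1) Case $s$ odd.} The leading coefficient in \eqref{top} never vanishes. Hence $1,y,\dots,y^{s-2}$ and the $\mathcal L(y^j)$, $j\geq0$, form a homogeneous basis of $\R[W][y]$ over $\R[W]$. So \eqref{lin2} with $\widetilde P_k=0$ determines $A_k,C_k^w,C_k^1,\dots,C_k^{s-2}$ uniquely. By induction we obtain a solution of \eqref{main} with $\widetilde P=P_0$. This gives \eqref{Ns}.

\textbf{(2) Case $s$ even.} The leading coefficient vanishes only for $j=s/2$. We obtain a basis by replacing $\mathcal L(y^{s/2})$ with $y^{3s/2-1}$. So \eqref{lin2} can be solved with $\widetilde P_k\in\R[W]\,y^{3s/2-1}$, which gives \eqref{Ne}. If $\d\phi/\d u_j(0)\neq0$ for some $j\geq s-1$, we renumber so that $j=s-1$ and take $\phi(\zeta,w)-\phi(0)$ as the new coordinate $\zeta_{s-1}$.

\section{Uniqueness of the formal transformations}

In each case we consider a solution $(A,C)$ of \eqref{main} between two normal forms of the same order. We put $a=\d_yA(0)\neq0$ and $\tilde y=\mathsf C_PA$. Up to terms of higher weight, $\tilde y=ay$ and $\mathsf S_PA=a$.

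\medskip
\noindent\textbf{Theorem \ref{T1}.} The terms of weight $s$ in \eqref{main} give
\[
C'(0)\,w-\tilde\eps a^sy^s=a^2(w-\eps y^s).
\]
Hence $\tilde\eps=\eps$, $C'(0)=1$ and $a=\pm1$, with $a=1$ if $s$ is odd. For even $s$, the map $(z,w)\mapsto(-z,w)$ sends normal forms to normal forms. Composing with it if necessary, we may assume that $a=1$. Then $(A,C)$ has the form \eqref{exp}. By Section 3 there is only one such map from $N_P$ to a normal form, and the identity is one. This completes the proof of Theorem~\ref{T1}.

\medskip
\noindent\textbf{Theorem \ref{T2}(a).} Here $P=\widetilde P=P_0$, and \eqref{main} reads
\[
C^w-\sum_{j=1}^{s-2}C^j\,\tilde y^{\,j}=\tilde y^{\,s}+P_0\cdot(\mathsf S_PA)^2 .
\]
Let $m$ be the least weight of a term in any of the series $C^w$, $C^jy^j$. The series $C^w,C^j$ do not depend on $y$. So the part of weight $m$ of the left side is a nonzero polynomial of degree at most $s-2$ in $y$. The right side has weight at least $s$, and therefore $m\geq s$.

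In weight $s$, the coefficient of $y^s$ gives $a^s=a^2$, so $a=1$. The other coefficients show that $C^w$ and $C^j$ begin with $w$ and $u_j$. Thus these components and $A$ have the form \eqref{exp}. The remaining components of $C$ do not occur in the equation. The uniqueness in Case (1) of Section 4 gives $A=y$, $C^w=w$ and $C^j=u_j$ for $j\leq s-2$. So every formal automorphism of \eqref{Ns} fixes the functions $z,\zeta_1,\dots,\zeta_{s-2},w$, as claimed.

\medskip
\noindent\textbf{Theorem \ref{T2}(b).} Set $W=0$ in \eqref{main}. We have $P(y,0)=-\eps y^s-cy^{3s/2-1}$, and similarly for $\widetilde P$. The leading terms give $\tilde\eps=\eps$ and $a=\pm1$. The map which multiplies $z$ by $-1$ and $\zeta_j$ by $(-1)^j$ preserves the form \eqref{Ne} and multiplies $c$ by $(-1)^{3s/2-1}$. So we may assume that $a=1$.

Write $A(y,0)=y+\sum_{k\geq1}\alpha_ky^{k+1}$. If $\alpha_1=\dots=\alpha_{k-1}=0$ and $k\leq s/2-1$, the coefficient of $y^{s+k}$ gives
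\[
\eps(s-2k-2)\,\alpha_k=\begin{cases}0,& k<s/2-1,\\ c-\tilde c,& k=s/2-1.\end{cases}
\]
By induction $\alpha_k=0$ for $k<s/2-1$. For $k=s/2-1$ the left side vanishes, so $\tilde c=c$. This completes the proof of Theorem~\ref{T2}.

\section{Proof of Theorem \ref{T3} and Corollary \ref{C} -- Divergence}

\begin{Lem}\label{pol}
Let $c_\nu(t)$, $\nu\in\mathbb N^d$, be complex polynomials in one variable with $\deg c_\nu\leq\mu(|\nu|+1)$ for some constant $\mu$. Suppose that $\sum c_\nu(t)X^\nu$ converges for a set of real $t$ which is not a null set. Then it converges for every $t$, and $\sum c_\nu'(0)X^\nu$ converges.
\end{Lem}

\begin{proof}
For some integer $R$, the compact set
\[
K=\{t\in[-R,R]:\ |c_\nu(t)|\leq R^{|\nu|+1}\text{ for all }\nu\}
\]
has measure $m>0$. For $N\geq1$ choose $t_0<\dots<t_N$ in $K$ with $|t_i-t_j|\geq|i-j|\,m/N$. If $c$ has degree at most $N$, Lagrange interpolation gives
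\[
\max_{t\in\C,\,|t|\leq\rho}|c(t)|\leq\frac{(2(\rho+R)N/m)^N}{N!}\max_K|c|\leq\Big(\frac{2e(\rho+R)}{m}\Big)^N\max_K|c| .
\]
So the $c_\nu$ are bounded exponentially in $|\nu|$, uniformly on each disc. Cauchy's estimate gives the last claim.
\end{proof}

Let $\Phi$ be the map of Theorem~\ref{PML} and let $G=W+g$. We attach to $M$ the two holomorphic formal series
\[
K_M=\kappa_0\circ\kappa_M=\kappa_0\circ\Phi^{-1}\circ\kappa_0\circ\Phi,\qquad S_M=(\d_WG)^{-1}\d_zG .
\]
The first converges exactly when $\kappa_M$ does.

The second converges if a local biholomorphism sends $M$ into $\C\times\R^{n-1}$. Indeed, let $H$ consist of the last $n-1$ components of such a map. By Proposition~\ref{maps}(a), $H=\chi\circ G$ for a formal map $\chi$. Since $dH(0)$ has rank $n-1$, the map $\chi$ is invertible. Hence $S_M=(\d_WH)^{-1}\d_zH$.

As in Remark~\ref{hom}, the coefficient of a monomial of normal weight $m$ in $K_M$ or $S_M$ is a universal polynomial in the coefficients of $F,E$, homogeneous of rank at most $m$. So Lemma~\ref{pol} applies to $K_M$ and $S_M$ in any family where $F_j,E_j$ are polynomials of degree at most $j-2$ in a real parameter.

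\begin{proof}[Proof of Theorem \ref{T3}]
Put $p(y)=y^k/(1-y)$ and consider the family
\[
M^r:\quad w=x^2+r^{-2}F(rx,ry,r^2u)+ir\,p(y),\qquad \Im\zeta=r^{-2}E(rx,ry,r^2u).
\]
It satisfies the degree condition, and $M^0$ is the quadric. Let $\dot f=\dot\beta+i\dot\alpha$ and $\dot g=\dot\gamma+i\dot\delta$ be the derivatives of $f$ and $g$ at $r=0$. Conjugation by $\kappa_0$ changes the signs of $\beta$ and $\delta$ only. Therefore
\begin{equation}\label{der}
\frac{d}{dr}K_{M^r}\Big|_{r=0}=(2\dot\beta,\,2i\dot\delta),\qquad
\frac{d}{dr}S_{M^r}\Big|_{r=0}=\d_\eta\dot\delta-i\,\d_\eta\dot\gamma .
\end{equation}

The derivatives solve \eqref{lin1} without the dots, with $(F,E)$ replaced by $(F_3+ip,E_3)$. The terms $F_3,E_3$ contribute polynomials. Up to these, $\dot\gamma=0$ and the $w$-component of $\dot\delta$ satisfies $\cc\dot\delta_w=-p$. On the quadric, $\cc=\cos(\sqrt w\,\d_\eta)$. Writing $\sec\xi=\sum_j\sigma_j\xi^{2j}$, we get
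\[
\dot\delta_w=-\sum_{j\geq0}\sigma_j\,w^j\,p^{(2j)}(\eta)
\]
up to a polynomial. We have $p^{(l)}(0)=l!$ for $l\geq k$, and $\limsup|\sigma_j|^{1/(2j)}=2/\pi$. So $\dot\delta_w(0,w)$ and $\d_\eta\dot\delta_w(0,w)$ diverge. By \eqref{der} and Lemma~\ref{pol}, both $K_{M^r}$ and $S_{M^r}$ diverge for almost every $r$.

Fix such a value $r=b>0$. The dilation $(z,W)\mapsto(bz,b^2W)$ sends $M^b$ to the submanifold $M_t$ of \eqref{Mt} with $t=b^{4-k}$. Hence $K_{M_t}$ and $S_{M_t}$ diverge for one value of $t$. By Lemma~\ref{pol}, now applied to the family $M_t$, they diverge for almost every $t$. This gives (a) and (b).
\end{proof}

\begin{Rem}
If $ip(y)$ is replaced by $xp(y)$, then $\dot g=0$ and $\cc\dot\beta=p/2$ up to polynomials, so $\dot\beta$ diverges. Thus part (a) also holds for the perturbation $t\,xy^k/(b-y)$. In particular, $\kappa_M$ can diverge for $M\subset\C\times\R^{n-1}$.
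\end{Rem}

\begin{proof}[Proof of Corollary \ref{C}]
(a) After a dilation we have $v_s=\eps$. Replace $F$ by a Taylor polynomial of degree $m\geq s$ which contains the given jet. If $s$ is odd, set $j=m$. If $s$ is even, choose $j>m$ with $j\equiv1\bmod s$. By Remark~\ref{jet}, we can then add a real multiple of $y^j$ to $F$ so that $a_j\neq0$.

Apply Theorem~\ref{T3} with $k>j$. We obtain a real algebraic surface $M_t$ with the given jet and with divergent $\kappa_{M_t}$. Its order is still $s$. If $s$ is even, it has a nonzero coefficient $a_j$ of odd index. By Theorem~\ref{T1}, its formal automorphism group is trivial.

Let $\iota(z,w)=(\bar z,\bar w)$. Then $\iota\circ\kappa_{M_t}$ is a formal biholomorphism from $M_t$ to its complex conjugate. It is the only one, and it diverges.

(b) First let $n=s$. Apply Theorem~\ref{T3} to \eqref{Ns} with $k=s+1$, and fix an admissible $b$. The submanifolds $M_t$ are real algebraic. Let $V^t$ be the series which Theorem~\ref{PML} assigns to $M_t$.

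The weight of a monomial is at least its normal weight. Hence $V^t-V^0$ has weight greater than $s$, and the recursion of Section 4 applies to $P=w-V^t$ with no preliminary changes. By Remark~\ref{hom}, $P_j$ has degree at most $s+j-2\leq(s-1)j$ in $t$. By induction in \eqref{lin2}, $A_j$ and $C_j$ have degree at most $(s-1)j$ in $t$. Composing the two normalizations, we obtain formal equivalences $\Psi_t$ from $M_t$ to $M_0$ whose coefficients satisfy the degree condition of Lemma~\ref{pol}.

Fix $t_0$. By Theorem~\ref{T2}(a), the only formal equivalence from $M_t$ to $M_{t_0}$ is $\Psi_{t_0}^{-1}\circ\Psi_t$, and this family satisfies the degree condition too. If it converged for a non-null set of $t$, it would converge for all $t$. All the $M_t$ would then be holomorphically equivalent to $M_0$, contrary to Theorem~\ref{T3}. So each holomorphic class contains $M_t$ only for a null set of $t$, and there are uncountably many classes.

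For $n>s$, take the products $M_t\times\R^{n-s}$. By the uniqueness in Theorem~\ref{T2}(a), the $\C^s$-component of any formal equivalence from $M_t\times\R^{n-s}$ to $M_{t_0}\times\R^{n-s}$ is $\Psi_{t_0}^{-1}\circ\Psi_t$. So holomorphically inequivalent factors give holomorphically inequivalent products.
\end{proof}

\end{document}
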